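\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bC{\mathbb C}\def\bD{\mathbb D}\def\bK{\mathbb K}\def\bN{\mathbb N}
\def\bQ{\mathbb Q}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cJ{\mathcal J}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cV{\mathcal V}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fk{\mathfrak k}
\def\fl{\mathfrak l}\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fq{\mathfrak q}
\def\fs{\mathfrak s}\def\ft{\mathfrak t}\def\fU{\mathfrak U}\def\fS{\mathfrak S}
\def\al{\alpha}\def\la{\lambda}\def\ph{\varphi}\def\del{\delta}\def\eps{\varepsilon}
\def\ro{\varrho}\def\inv{^{-1}}
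\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[Spherical transforms of Schwartz functions]
{Spherical transforms of Schwartz functions\\ on Gelfand pairs of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(G,K)$ be a Gelfand pair, with $G$ a Lie group and $G/K$ connected. A system $\cD$ of $d$ symmetric generators of the invariant differential operators on $G/K$ identifies the support of the Plancherel measure with a closed set $\Sigma_\cD\subset\bR^d$.

We prove that the spherical transform is an isomorphism from the bi-$K$-invariant $L^2$-Schwartz space of $G$ onto the space of restrictions to $\Sigma_\cD$ of functions in $\cS(\bR^d)$. Fischer, Ricci and Yakimova obtained this for nilpotent pairs satisfying Vinberg's condition. Here $G$ is unrestricted: it may have exponential growth, discrete series, and simple factors with infinite centre. We also prove the corresponding statement for homogeneous vector bundles, for all commutative $K$-types at once.
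\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a Lie group and $K$ a compact subgroup such that $G/K$ is connected. One calls $(G,K)$ a {\it Gelfand pair} when the following equivalent conditions hold:
\begin{enumerate}
\item[(i)] the convolution algebra $L^1(K\backslash G/K)$ is commutative;
\item[(ii)] the algebra $\bD(G/K)$ of $G$-invariant differential operators is commutative.
\end{enumerate}
The {\it nilpotent} pairs, where $G=N\ltimes K$ with $N$ nilpotent, lie at one end of this class. The symmetric pairs of the noncompact type lie at the other.

The spherical functions are the bi-$K$-invariant joint eigenfunctions $\ph$ of $\bD(G/K)$ with $\ph(e)=1$, and the spherical transform is
\begin{equation}\label{transform}
\cG f(\ph)=\int_Gf(x)\ph(x\inv)\,dx\ .
\end{equation}
We consider it on the {\it tempered} spherical functions, those in the support of the Plancherel measure. Fix symmetric generators $\cD=(D_1,\dots,D_d)$ of $\bD(G/K)$. The $d$-tuples $\xi$ of eigenvalues of the tempered spherical functions form a closed set $\Sigma_\cD\subset\bR^d$, cf.~\cite{FeRu}, and $\cG f$ becomes a function on $\Sigma_\cD$.

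Let $|x|$ be the distance from $eK$ to $xK$ in an invariant Riemannian metric. The Schwartz space $\cC(G)$ consists of the smooth functions with
$$
\big\|(1+|x|)^kDf\big\|_{L^2(G)}<\infty
$$
for all $k$ and all left-invariant differential operators $D$. Let $\cS(\Sigma_\cD)$ be the Fr\'echet space obtained from $\cS(\bR^d)$ by factoring out the functions which vanish on $\Sigma_\cD$. We study the following property:
\begin{equation*}
\text{\it $\cG$ is a topological isomorphism from $\cC(K\backslash G/K)$ onto $\cS(\Sigma_\cD)$.}\tag{S}
\end{equation*}

If $G$ has polynomial growth, $\cC(G)$ is the ordinary Schwartz space and all bounded spherical functions are tempered. Then (S) is the property conjectured for nilpotent pairs in \cite{FR,FRY1} and proposed for pairs of polynomial growth in \cite{ADR3}. In exponential growth the bounded spherical functions depend on complex parameters, and the formulation above takes the place of the one in \cite{ADR3}.

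The literature contains proofs of Property (S) for:
\begin{enumerate}
\item[(i)] nilpotent pairs with $N$ abelian, by G.~Schwarz's theorem \cite{Sch}, or with $N$ a Heisenberg group \cite{ADR1,ADR2};
\item[(ii)] nilpotent pairs satisfying Vinberg's condition that $K$ be irreducible on $\fn/[\fn,\fn]$; this is the main theorem of Fischer, Ricci and Yakimova \cite{FRY3}, see also \cite{FR,FRY1,FRY4};
\item[(iii)] compact pairs and some strong Gelfand pairs of polynomial growth, among them motion groups of low dimension \cite{ADR3,ADR4,ADR5};
\item[(iv)] symmetric pairs of the noncompact type, where, in view of \cite{Sch}, it is a theorem of Harish-Chandra, cf.~\cite{An}.
\end{enumerate}

Our main theorem removes Vinberg's condition, nilpotency and polynomial growth.

\begin{theorem}\label{main}
Property {\rm(S)} holds for every Gelfand pair $(G,K)$ with $G$ a Lie group and $G/K$ connected.
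\end{theorem}

As an illustration, let $G$ be the semidirect product of the universal cover of ${\rm SL}_2(\bR)$ with $K={\rm SO}_2$. With the rotation generator and the Casimir operator suitably normalised,
\begin{equation}\label{example}
\Sigma_\cD=\{\xi_2\ge0\}\cup\bigcup_{j\in\bN}\Big\{\xi_2=-\big(|\xi_1|-j-\tfrac12\big)^2,\ |\xi_1|\ge j+\tfrac12\Big\}\ .
\end{equation}
The arcs come from the relative discrete series and are tangent to the half-plane of the principal series. The theorem says that all the matching conditions between the two series amount to smooth extendability to the plane.

We obtain Theorem \ref{main} from a statement on vector bundles. Call $\tau\in\widehat K$ {\it commutative} if it occurs at most once in every irreducible unitary representation of $G$. Given a set $\cT$ of commutative types, let $\cC_\cT$ be the space of $K$-central functions in $\cC(G)$ whose right $K$-types belong to $\cT$. It has its own spherical transform and spectrum, recalled in Section \ref{generalities}.

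\begin{theorem}\label{types}
Let $G$ and $K$ be connected, and assume that $\fk$ contains no nonzero ideal of $\fg$. For every nonempty set $\cT$ of commutative $K$-types, finite or infinite, $\cG$ is a topological isomorphism from $\cC_\cT$ onto $\cS(\Sigma_\cD)$.
\end{theorem}

The inclusion $\cS(\Sigma_\cD)\subseteq\cG(\cC_\cT)$ is a variant of Hulanicki's theorem \cite{H,ADR2,Mar}. The real task is to extend $\cG f$ off the spectrum. In \cite{FRY3} this is done by induction on quotient pairs, with a Hadamard-type formula which is verified case by case. Our proof uses no classification. We describe it briefly.

The spectrum is a union of infinitely many semialgebraic pieces. They may touch, as in \eqref{example}, and accumulate, as the rays of the Heisenberg fan do. In Section \ref{reductions} we localise to $|x|\le R$, $|\xi|\le R$, where we may lose a power of $R$. We also use Vinberg's structure theorem to split $G$ into a vector group, a compact extension of a two-step nilpotent group, and simple groups.

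Section \ref{composite} contains the main tool, a composite function theorem for polynomial maps on finite unions of cubes. For a single map, the qualitative statement is due to Bierstone and Milman \cite{BM}, see also \cite{BMP}. We need an estimate which is polynomial in the arithmetic height of the coefficients and {\it independent of the number of cubes}. The independence comes from Fefferman's finiteness principle \cite{Fe} and from a uniform Chevalley lemma, proved in the Appendix.

In Sections \ref{nilpotent} and \ref{simple} we cover the spectrum of each factor by finitely many polynomial images of cubes. For the nilpotent factor, pieces which are very close together are merged into one by means of Markov's inequality. The use of that inequality in smooth extension problems goes back to Paw\l ucki and Ple\'sniak \cite{PP}. For the simple factors, the cubes come from the tempered dual. Section \ref{conclusion} concludes the proof.

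\section{Generalities on commutative $K$-types}\label{generalities}

In this section $G/K$ is connected and $\cT$ is a nonempty set of commutative types. Gelfand pairs correspond to $\cT=\{1\}$.

\subsection{Trace functions and spectra}\label{spectra}

We refer to \cite{RS} for the basic theory. In particular, $\tau$ is commutative if and only if the invariant differential operators on the associated bundle over $G/K$ commute. These operators form a quotient of the finitely generated algebra $\fU(\fg)^K$. If a commutative type exists, then $(G,K)$ is a Gelfand pair and $G$ is unimodular.

Let $\pi$ be irreducible and unitary, containing $\tau$ exactly once, and let $P_\tau$ be the isotypic projection. The {\it trace function} of $(\pi,\tau)$ is
$$
\psi(x)=\tr\big(P_\tau\pi(x)P_\tau\big)\ ,
$$
and its spherical function is $\ph=\psi/d_\tau$, where $d_\tau=\dim\tau$. An element $b\in\fU(\fg)^K$ acts on the range of $P_\tau$ as the scalar $b\ph(e)$. Since $\ph$ is analytic and $K$-central, these scalars determine it when $G$ is connected. We use the same terms when $K$ is only compact modulo the centre. We call $\pi$ {\it tempered} if it is weakly contained in the regular representation.

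Consider the algebra of operators induced by $\fU(\fg)^K$ on functions with right $K$-types in $\cT$, and let $\cD=(D_1,\dots,D_d)$ be symmetric generators of it. Let $\Sigma_\cD\subset\bR^d$ be the closed set of their eigenvalues on the pairs $(\pi,\tau)$ with $\pi$ tempered and $\tau\in\cT$. Define $\cG$ by \eqref{transform}, and define $L^2_\cT$ in analogy with $\cC_\cT$. By the Plancherel--Godement theorem, $\cG$ extends to a unitary map
$$
L^2_\cT\longrightarrow L^2(\Sigma_\cD,\beta)\ ,\qquad {\rm supp}\,\beta=\Sigma_\cD\ ,
$$
which turns $D_j$ into multiplication by $\xi_j$.

For an irreducible representation $\tau$ of a compact connected group, $|\tau|$ is the norm of its highest weight. By the Harish-Chandra isomorphism, the enveloping algebra of such a group contains finitely many central elements whose eigenvalues are integers and separate the irreducible representations. We call them {\it separating elements}.

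\subsection{Kernels of Schwartz multipliers}

\begin{proposition}\label{hulanicki}
For every $g\in\cS(\bR^d)$ there is $f\in\cC_\cT$ with $\cG f=g$ in $L^2(\Sigma_\cD,\beta)$.
\end{proposition}

\begin{proof}
Let $\Delta\in\fU(\fg)^K$ be a nonnegative Laplacian, and let $\la(\xi)$ be a real polynomial giving the eigenvalue of $1+\Delta$. Mollifying $|x|$, we obtain a smooth bi-$K$-invariant function $r=|x|+O(1)$ whose left-invariant derivatives of positive order are bounded.

Call a bounded operator $B$ on $L^2_\cT$ regular if $t\mapsto e^{itr}Be^{-itr}$ is $C^\infty$ in norm. Regular operators preserve the space $\cH^\infty$ of functions $u$ with $r^ku\in L^2_\cT$ for all $k$. Conjugating a left-invariant differential operator by $e^{itr}$ gives a polynomial in $t$, whose coefficients are bounded between the appropriate Sobolev spaces. So, for $l$ large, the commuting self-adjoint operators
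$$
B_0=(1+\Delta)\inv\ ,\qquad B_j=D_j(1+\Delta)^{-l}
$$
are regular. By Duhamel's formula, the $k$-th derivative in $t$ of $e^{itr}e^{is\cdot B}e^{-itr}$ is $O\big((1+|s|)^k\big)$. By Fourier inversion, $h(B_0,\dots,B_d)$ is regular for $h\in C_c^\infty(\bR^{d+1})$.

Take $\kappa\in C_c^\infty(\bR)$ with $\kappa(0)=1$. Then $\tilde g(\xi,s)=g(\xi)\kappa\big(s-\la(\xi)\big)$ is a Schwartz function. Hence $\tilde g(b_0^{-l}b_1,\dots,b_0^{-l}b_d,b_0\inv)$, extended by $0$ for $b_0\le0$, is smooth. It follows that $g(\cD)$ is regular.

A local parametrix for $(1+\Delta)^l$, averaged over $K$ and projected on the types in $\cT$, gives compactly supported $u,w\in L^2_\cT$ with $1=\la^l\cG u+\cG w$. Then
$$
f=(\la^lg)(\cD)u+g(\cD)w
$$
belongs to $\cH^\infty$, and $\cG f=g$. Replacing $g$ by $\la^kg$ we get $(1+\Delta)^kf\in\cH^\infty$ for all $k$. Elliptic estimates on unit balls give $f\in\cC_\cT$.
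\end{proof}

\section{Reductions}\label{reductions}

We write $\|\cdot\|_m$ for $C^m$-norms. The parameter $R$ is an integer, $R\ge2$. Constants, including those in $O(1)$, may depend on the groups, on $\cD$ and on orders of differentiation. They never depend on $R$ or on a representation.

\subsection{Localisation}

Both theorems follow from the next estimate, which is proved in Section \ref{conclusion}.

\begin{proposition}\label{estimate}
Under the hypotheses of Theorem \ref{types}, for every $m$ there is $M$ with the following property. If $f\in L^2_\cT$ is supported where $|x|\le R$, there is $g\in C^\infty(\bR^d)$ with
$$
g=\cG f\ \text{ on }\Sigma_\cD\cap\{|\xi|\le R\}\ ,\qquad \|g\|_m\le R^M\|f\|_{L^2}\ .
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{types}, given Proposition \ref{estimate}]
Taking $m=0$ and $f=\ph\,1_{\{|x|\le R\}}$, we see that the $L^2$-norm of a tempered $\ph$ on balls grows polynomially. So \eqref{transform} converges absolutely for $f\in\cC_\cT$.

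Write $f=\sum_{i\ge0}f_i$ by means of a dyadic partition of unity in the function $r$ above. Let $1=\sum_{j\ge0}\kappa_j$ be a dyadic partition of unity on $\bR^d$. With $L=1+\sum D_\nu^2$,
$$
\kappa_j\,\cG f_i=\kappa_j\,(1+|\xi|^2)^{-k}\,\cG(L^kf_i)\ .
$$
By Proposition \ref{estimate} with $R\approx2^{i+j}$, this has an extension in $C_c^\infty$ whose $m$-th Schwartz norm is at most
$$
C\,2^{(i+j)M+jm-2jk}\,\|L^kf_i\|_{L^2}\ .
$$
For $k$ large, the sum over $i,j$ is bounded by a continuous seminorm of $f$. Since $\cS(\Sigma_\cD)$ is complete, $\cG$ maps $\cC_\cT$ continuously into it. The map is injective by the Plancherel theorem, and surjective by Proposition \ref{hulanicki}, since $\beta$ has full support. The open mapping theorem concludes the proof.
\end{proof}

\subsection{Disconnected groups}

The following argument adapts the one used for normal extensions in \cite{ADR2,FRY1}.

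\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{types}]
By Proposition \ref{hulanicki} and the closed graph and open mapping theorems, it suffices to extend $\cG f$ for each $f\in\cC(K\backslash G/K)$. The choice of $\cD$ is irrelevant \cite[Lemma 3.1]{ADR2}, and we may assume that $G$ acts effectively on $G/K$.

Let $G^\circ,K^\circ$ be the identity components. The Poisson algebra $\fS(\fg/\fk)^{K^\circ}$ is algebraic over the Poisson-commutative algebra $\fS(\fg/\fk)^K$, hence it is Poisson-commutative. By Rybnikov's theorem \cite{Ry}, this implies that $(G^\circ,K^\circ)$ is a Gelfand pair.

The finite group $F=K/K^\circ$ acts on $\bD(G^\circ/K^\circ)$, with fixed algebra $\bD(G/K)$. Choose symmetric generators $\cD^\circ$ which are a basis of a real $F$-stable space, and let $\rho$ be a real Hilbert basis for the resulting linear action of $F$. We take $\cD=\rho(\cD^\circ)$.

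By Theorem \ref{types}, the transform of $f_{|G^\circ}$ has a Schwartz extension, which we may average over $F$. By Schwarz's theorem for Schwartz functions \cite[Section 6]{ADR2}, the extension has the form $h\circ\rho$ with $h$ Schwartz. Let $\ph$ correspond to $\xi\in\Sigma_\cD$. By the Bochner--Godement theorem, $\ph_{|G^\circ}$ is the average of spherical functions of $(G^\circ,K^\circ)$ against a probability measure on $\Sigma_{\cD^\circ}$. The eigenvalue equations force this measure to be supported on the finite set $\rho\inv(\xi)$. Since $G=G^\circ K$, we get $\cG f(\xi)=[G:G^\circ]\,h(\xi)$.
\end{proof}

\subsection{Splitting the group}

From now on the hypotheses of Theorem \ref{types} are in force. Vinberg's structure theorem (\cite[Th.~5]{V}, see also \cite[Ch.~13]{W}) gives $\fg=\fl\ltimes\fn$, where $\fn$ is nilpotent of step at most two, $\fl\supseteq\fk$ is reductive, and $\fl$ and $\fk$ have the same polynomial invariants on $\fn$.

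In particular $\fl$ preserves an inner product on $\fn$, so its noncompact simple ideals act trivially on $\fn$. The universal cover of $G$ is therefore
$$
\tilde G=\big(N\rtimes(Z_0\times H_0)\big)\times S_1\times\dots\times S_\ell\ ,
$$
with $Z_0$ a vector group, $H_0$ compact semisimple and each $S_j$ simple and noncompact. The analytic subgroup $\tilde K$ with Lie algebra $\fk$ is contained in $Z_0\times H_0\times\prod K_j$, where $K_j\subset S_j$ is the preimage of a maximal compact subgroup of the adjoint group.

Let $T$ be the closure of the image of $Z_0$ in ${\rm Aut}(N)$. It is a torus, and we let it act trivially on the other factors. Set $G^\sharp=\tilde G\rtimes T$. If $\bar z$ denotes the image of $z\in Z_0$ in $T$, the elements $z\bar z\inv$ form a central vector group $Z$. With $H=T\times H_0$ and $Q=N\rtimes H$,
$$
G^\sharp=Z\times Q\times\prod S_j\ \supseteq\ K^\sharp:=Z\times H\times\prod K_j\ \supseteq\ \tilde KT\ .
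$$

\begin{proposition}\label{splitting}
Let $(\pi,\tau)$ correspond to $\xi\in\Sigma_\cD$. Then $\pi$ extends to $G^\sharp$ in such a way that:
\begin{enumerate}
\item[\rm(i)] the range of $P_\tau$ lies in an irreducible $K^\sharp$-subspace, whose type $\ro^\sharp$ is commutative for $G^\sharp$;
\item[\rm(ii)] each $b\in\fU(\fg^\sharp)^{K^\sharp}$ acts on this subspace as $q_b(\xi)$, where the polynomial $q_b$ depends only on $b$;
\item[\rm(iii)] the trace function of $(\pi,\ro^\sharp)$ is a product
$$
\Psi(z,x_0,\dots,x_\ell)=e^{i\zeta\cdot z}\,\psi_0(x_0)\psi_1(x_1)\cdots\psi_\ell(x_\ell)
$$
of trace functions of commutative types, and $\psi_1,\dots,\psi_\ell$ come from tempered representations.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $v\ne0$ in the range of $P_\tau$. The group $Z_0$ commutes with $\tilde K$, so it acts on $v$ by scalars. Thus $\langle\pi(x)v,v\rangle$ is invariant under conjugation by $Z_0$, and hence under $T$. The rule $\pi(t)\pi(x)v=\pi(t\cdot x)v$ extends $\pi$ to $G^\sharp$, with $T$ acting trivially on the range of $P_\tau$. Since $K^\sharp$ is compact modulo the centre and $\tau$ occurs once, this range lies in one irreducible $K^\sharp$-subspace.

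The kernel $\Gamma$ of $\tilde K\to K$ is central in $G^\sharp$, so it acts trivially in every irreducible representation containing $\ro^\sharp$. The invariant differential operators for $(G^\sharp/\Gamma,K\times T,\tau\otimes1)$ form a subalgebra of those for $(G,K,\tau)$. So $\tau\otimes1$ is commutative, and therefore $\ro^\sharp$ is.

For (ii), observe that $b$ is congruent modulo $\fU(\fg^\sharp)\ft$ to an element of $\fU(\fg)^K$.

The factors of $G^\sharp$ are of type I, so $\pi$ and $\ro^\sharp$ are tensor products. Each factor of $\ro^\sharp$ is commutative, as one sees by varying the corresponding factor of $\pi$. Finally, the kernel of $\tilde G\to G$ is amenable. So $\pi$ is tempered on $\tilde G$, and hence on each $S_j$.
\end{proof}

\section{Composite functions on unions of cubes}\label{composite}

\subsection{Moderate numbers and moderate maps}

A complex number is {\it $R$-moderate} if it is a root of a nonzero integer polynomial of degree $O(1)$ with coefficients of size $R^{O(1)}$. Such a number has modulus $R^{O(1)}$. The class is stable under conjugation, under $O(1)$ field operations, and under taking roots of nonzero polynomials of degree $O(1)$.

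Semialgebraic sets and functions are always meant to be defined over $\bQ$. By the last remark, {\it a semialgebraic function takes moderate values at moderate points}.

The next lemma is our source of moderate numbers. If $M$ is a compact Lie group and $\cV$ an $M$-module, let $\cV_\mu$ be the space of $M^\circ$-highest weight vectors of weight $\mu$. By Frobenius reciprocity,
\begin{equation}\label{frobenius}
\dim\cV_\mu\le[M:M^\circ]\qquad\text{if $\cV$ is multiplicity free.}
\end{equation}

\begin{lemma}\label{eigenvalues}
Fix a compact connected Lie group $H$, a closed subgroup $M$ and $u\in\fU(\fh)^M$, all defined over the algebraic numbers. If $\ro\in\widehat H$ is multiplicity free on $M$ and $|\ro|\le R$, the eigenvalues of $d\ro(u)$ are $R$-moderate.
\end{lemma}

\begin{proof}
Take a Chevalley basis of $\fh_\bC$. It preserves a lattice in the representation space $V_\ro$. Let $F$ be a number field over which $u$, a Borel subalgebra of $\fm_\bC$ and the cocharacters of its torus are defined.

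A fixed integer multiple of each eigenvalue is an algebraic integer. The conjugates of an eigenvalue are eigenvalues of conjugates of $u$, so they have modulus $R^{O(1)}$. Each eigenvalue occurs on some space $(V_\ro)_\mu$, which is defined over $F$. By \eqref{frobenius}, its degree is bounded.
\end{proof}

A map $p:Y\to\bR^d$ is {\it $R$-moderate} if $Y$ is a finite disjoint union of copies of $[-1,1]^a$, with $a=O(1)$, and $p$ is given on each cube by polynomials of degree $O(1)$ with $R$-moderate coefficients. The number of cubes is arbitrary. We identify boxes having moderate vertices with cubes, add dummy variables when needed, and identify $\bC^d$ with $\bR^{2d}$.

As in \cite{BM}, $g\in C^\infty(Y)$ is {\it formally composite} if, for all $b\in p(Y)$ and $k\in\bN$, there is a polynomial $P$ such that the derivatives of $g-P\circ p$ of order less than $k$ vanish on $p\inv(b)$. Here $P$ can be taken of degree less than $k$. By finite-dimensional duality, the condition is equivalent to the following:
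\begin{equation}\label{dual}
\parbox{0.8\textwidth}{\it every finite linear combination of derivatives at points of a fibre of $p$ which annihilates all the functions $P\circ p$ annihilates $g$.}
\end{equation}
Formally composite functions form a closed subalgebra of $C^\infty(Y)$ containing $C^\infty(\bR^d)\circ p$. Their tensor products are formally composite for the product map.

\begin{theorem}\label{cubes}
For every $m$ there is $M$, depending only on $m$, $d$ and the constants in the definition of moderateness, with the following property. If $p:Y\to\bR^d$ is $R$-moderate and $g$ is formally composite, then
$$
g=h\circ p\ ,\qquad h\in C_c^\infty(\bR^d)\ ,\qquad\|h\|_m\le R^M\|g\|_M\ .
$$
\end{theorem}

In the proof we may assume that $g$ is real.

\subsection{Taylor developments}

In this subsection the number of cubes, their dimension and the degree of $p$ are fixed, while $p$ has arbitrary real coefficients. The letter $\Lambda$ denotes a positive semialgebraic function of these coefficients, which may change from line to line.

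We use a uniform \L ojasiewicz inequality. If $\phi(t,\del)\ge0$ is semialgebraic and nonincreasing in $\del\in(0,1]$, there is an integer $e\ge1$ such that
\begin{equation}\label{loj}
\sup_\del\,\del^e\phi(t,\del)<\infty\qquad\text{for all }t\ .
\end{equation}
Indeed, $\phi(t,\cdot)$ satisfies a polynomial equation whose degree is bounded independently of $t$, and \cite[Prop.~2.6.1]{BCR} applies. The supremum is semialgebraic in $t$.

We also use the following localisation. Fix a smooth $\kappa$ on $\bR^d$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Suppose that $g_0$ is formally composite, $\|g_0\|_{2k}\le\Lambda$, $0<\del\le1$, and $|g_0|\le\Lambda\del^s$ where $|p-b|\le2\del$. Then $g_1=g_0\,\kappa\big((p-b)/\del\big)$ is formally composite, and
\begin{equation}\label{localise}
\|g_1\|_k\le C\|g_1\|_0^{1/2}\|g_1\|_{2k}^{1/2}\le\Lambda\del^{s/2-k}\ .
\end{equation}

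\begin{lemma}\label{taylor}
For every $s\ge1$ there are $M$ and $\Lambda$ with the following property. If $g$ is formally composite, $\|g\|_M\le1$ and $b\in p(Y)$, there is a polynomial $P$ of degree at most $M$, with coefficients bounded by $\Lambda$, such that
$$
|g-P\circ p|\le\Lambda\,|p-b|^s\qquad\text{on }Y\ .
$$
\end{lemma}

\begin{proof}
{\it Step 1.} We first allow a semialgebraic constant $c(p,b)$ in place of $\Lambda$.

Let $F=p\inv(b)$ and $d(y)=\min\{1,\dist(y,F)\}$, different cubes being at infinite distance. Applying \eqref{loj} to $\sup\{|p(y)-b|\inv:d(y)\ge\del\}$ gives $d(y)^e\le c(p,b)|p(y)-b|$.

Set $k=es$, and take $P$ of degree less than $k$ as in the definition of formally composite functions. The maximum over $F$ of the derivatives of $P\circ p$ of order less than $k$ is a seminorm of $P$, semialgebraic in $(p,b,P)$, and it is at most $\|g\|_k$. Subtracting an element of its null space, we may assume that the coefficients of $P$ are bounded by $c(p,b)\|g\|_k$. Taylor's formula at a nearest point of $F$ gives, after enlarging $c$,
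$$
|g-P\circ p|\le c(p,b)\,\|g\|_k\,|p-b|^s\ .
$$

{\it Step 2.} Consider semialgebraic families of sets $Z_p\subseteq p(Y)$. We prove the lemma for $b\in Z_p$ and all $s$, by induction on $\max_p\dim Z_p$, starting from empty sets.

Fix $s$, and let $c$ and $k$ be as in Step 1. Let $Z'_p$ be the set of points of $\overline{Z_p}$ near which $c(p,\cdot)_{|Z_p}$ is unbounded. It is compact and semialgebraic. Its dimension is smaller than that of $Z_p$, because the same holds for $\overline{Z_p}\setminus Z_p$ and for the discontinuity set of a semialgebraic function. Set $\del=\min\{1,\dist(b,Z'_p)\}$. By compactness and \eqref{loj}, there is $e'$ such that
$$
c(p,b)\le\Lambda\del^{-e'}\qquad(b\in Z_p,\ \del>0)\ .
$$
This settles the case $\del=1$, and the inductive hypothesis settles the case $\del=0$.

Otherwise, take $b'\in Z'_p$ with $|b-b'|=\del$. Let $P'$ be given by the inductive hypothesis at $b'$, with exponent $s'=2(k+e'+s)$. Set $g_0=g-P'\circ p$, and let $g_1$ be its localisation at $b$. By \eqref{localise}, $\|g_1\|_k\le\Lambda\del^{e'}$. So Step 1 gives $P_1$, with coefficients bounded by $\Lambda$, such that $|g_1-P_1\circ p|\le\Lambda|p-b|^s$.

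The difference $g_0-g_1$ vanishes where $|p-b|\le\del$. Elsewhere $|p-b'|\le2|p-b|$, so it is bounded by $\Lambda|p-b|^s$. Hence $P=P'+P_1$ has the required properties.
\end{proof}

\begin{lemma}\label{points}
For all $m,j$ there are $M$ and $\Lambda$ with the following property. If $g$ is formally composite and $E\subseteq p(Y)$ has at most $j$ points, there is $h\in C_c^\infty(\bR^d)$ with $h\circ p=g$ on $p\inv(E)$ and $\|h\|_m\le\Lambda\|g\|_M$.
\end{lemma}

\begin{proof}
The case $j=1$ is clear, since $g$ is constant on fibres. Assume the statement for $j-1$ points, with $M=k$. Let $E$ have $j$ points and diameter $\del$. It splits into two nonempty parts at distance at least $\del/j$ from each other. Gluing with a cut-off, we find for every formally composite $g'$ an interpolant on $E$ with $C^m$-norm at most
\begin{equation}\label{glue}
\Lambda\max\{1,\del^{-m}\}\|g'\|_k\ .
\end{equation}
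This suffices if $\del\ge1$.

If $\del<1$, normalise $\|g\|_M=1$ with $M$ large. Take $b\in E$, and $P$ from Lemma \ref{taylor} with $s=2(k+m+1)$. The localisation $g_1$ of $g-P\circ p$ agrees with $g-P\circ p$ on $p\inv(E)$, and $\|g_1\|_k\le\Lambda\del^m$ by \eqref{localise}. Apply \eqref{glue} to $g_1$ and add $P\,\kappa(\cdot-b)$.
\end{proof}

\subsection{Proof of Theorem \ref{cubes}}

Fefferman's finiteness principle \cite{Fe} provides $j$ and $C$, depending only on $m$ and $d$, with the following property. Suppose that a function on a set $E\subset\bR^d$ can be interpolated, on each subset of at most $j$ points, by a function of $C^{m+1}$-norm at most $1$. Then it has an extension to $\bR^d$ of $C^m$-norm at most $C$.

We apply this to the function induced by $g$ on $E=p(Y)$. Any $j$ points of $E$ lie in the images of at most $j$ cubes. We use Lemma \ref{points} for those cubes only, and $\Lambda\le R^{O(1)}$ by moderateness. Hence, for every $m$,
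\begin{equation}\label{finite}
g=h_m\circ p\ ,\qquad h_m\in C_c^m(\bR^d)\ ,\qquad\|h_m\|_m\le R^{M(m)}\|g\|_{M(m)}\ .
\end{equation}

To pass to $C^\infty$ we need the next lemma, which is proved in the Appendix. For the r\^ole of such estimates in composite function problems, see \cite{BMP,ABM}.

\begin{lemma}\label{chevalley}
Given $d,D,m$, there is $l=l(m)\ge m$ with the following property. Let $\Gamma$ be any set of polynomial curves $\gamma:\bC\to\bC^d$ of degree at most $D$, with $\gamma(0)=0$. Let $P$ be a polynomial with $P(\gamma(t))=O(t^l)$ for all $\gamma\in\Gamma$. Then there is a convergent power series $P^*$, with the same $m$-jet as $P$ at $0$, such that $P^*\circ\gamma=0$ for all $\gamma\in\Gamma$.
\end{lemma}

Let $\cJ$ be the ideal of smooth functions vanishing on $E$. We claim that every $u\in C_c^{l(m)}$ vanishing on $E$ is a $C^m$-limit of elements of $\cJ$.

Given $b\in E$, apply the lemma to the Taylor polynomial of $u$ at $b$ and to the curves
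$$
\gamma(t)=p\big(y_0+t(y-y_0)\big)-b\ ,
$$
where $y_0\in p\inv(b)$ and $y$ lies in the same cube as $y_0$. The analytic function $P^*(p-b)$ vanishes near each $y_0$. By compactness, $P^*(\cdot-b)$ vanishes on $E$ near $b$. So at every point $u$ has the same $m$-jet as some element of $\cJ$. By Whitney's spectral theorem \cite[Ch.~II]{Mal}, this characterises the closure of $\cJ$ in $C^m$, and the claim follows.

Set $h'_k=h_{l(k)}$. Given $\eps>0$, choose $u_k\in\cJ$ with $\|h'_{k+1}-h'_k-u_k\|_k\le\eps2^{-k}$, all supports lying in a fixed ball. Then
$$
h=h'_m+\sum_{k\ge m}(h'_{k+1}-h'_k-u_k)
$$
belongs to every $C^k$, satisfies $h\circ p=g$, and $\|h\|_m\le\|h'_m\|_m+2\eps$. Together with \eqref{finite}, this proves the theorem.\qed

\section{Trace functions on the nilpotent factor}\label{nilpotent}

We consider $Q=N\rtimes H$. Here and in Section \ref{simple}, $|x|$ is the distance from $e$ in a left-invariant Riemannian metric.

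The structure constants of $\fn$ need not be algebraic. For this reason we work with the free two-step algebra $\fn^+=\fn\oplus\Lambda^2\fn$ generated by the $H$-module $\fn$. It maps onto $\fn$, and it is defined over the algebraic numbers together with the action of $H$.

The algebra $\cE=\big(\fU(\fn^+)\otimes\fU(\fh)\big)^H$ is finitely generated. We grade it by giving $\fn$ degree $1$ and $\fh$ degree $0$. Fix homogeneous generators with algebraic coefficients, including $-\sum X_i^2\otimes1$ for an orthonormal basis $\{X_i\}$ of $\fn$. Send $u\otimes w$ to the product of the image of $u$ in $\fU(\fn)$ with the antipode of $w$. This takes the generators to elements of $\fU(\fq)^H$, and we let $\eta(\psi)$ be the tuple of their eigenvalues for a trace function $\psi$.

\begin{proposition}\label{Q}
Let $\ro\in\widehat H$ be commutative for $Q$, with $|\ro|\le R$. For each $n\in\bN$ there are an $(R+n)$-moderate map $p_n$, on a union of cubes $Y_n$, and a polynomial $P_n(\eta;x)$, depending continuously on $x$ for $|x|\le R$, such that:
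\begin{enumerate}
\item[\rm(i)] if $\psi$ is a trace function of type $\ro$ and $|\eta(\psi)|\le R$, then $\eta(\psi)\in p_n(Y_n)$ for all $n$, and $\psi(x)=\sum_nP_n(\eta(\psi);x)$;
\item[\rm(ii)] $\|P_n(p_n(\cdot);x)\|_k\le2^{-n}(R+n)^{O(1)}$ for every $k$.
\end{enumerate}
\end{proposition}

\subsection{Fock representations}

Let $M\subseteq H$ be closed and $W$ a unitary $M$-module. Give the polynomial algebra $\fS(W)$ the Fock inner product. Let $a^*(w)$ be multiplication by $w$, and $a(w)$ the adjoint derivation. For {\it arbitrary} $M$-equivariant real-linear maps $A:\fn\to W$ and $\omega:\fn\to\bR$, the operators
$$
\pi_{A,\omega}(X)=a^*(AX)-a(AX)+i\omega(X)\qquad(X\in\fn)
$$
have scalar commutators, so they define a representation of $\fn^+$. Their exponentials are unitary.

By the Stone--von Neumann theorem, every irreducible unitary representation of $N$ has this form, cf.~\cite[Section 2.1]{FRY3}. Here $A$ is onto, and $M$ is the stabiliser of the equivalence class, which is also the stabiliser of a point of $\fn^*$. Up to conjugation, only finitely many pairs $(M,W)$ arise. We may assume that they are defined over the algebraic numbers, since each orbit type in $\fn^*$ contains a point with algebraic coordinates. We fix one such pair, and algebraic linear coordinates for $A$ and $\omega$.

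By Mackey's theory, the irreducible representations of $Q$ are the $\Ind_{N\rtimes M}^Q(\pi_{A,\omega}\otimes\sigma)$ with $\sigma\in\widehat M$. The multiplicity of $\ro$ in such a representation equals that of $\sigma^*$ in
$$
\cV=\fS(W)\otimes V_\ro^*\ .
$$
Hence $\cV$ is multiplicity free under $M$. Writing out the Frobenius embedding of $V_\ro$ gives, for $x=(\exp X)k_0$,
\begin{equation}\label{psiQ}
\psi(x)=d_\ro\int_H\big\langle\big(e^{\pi_{A,\omega}(kX)}\otimes\ro^*(kk_0\inv k\inv)\big)u,u\big\rangle\,dk\ ,
\end{equation}
where $u$ is any unit vector in the component of $\cV$ of type $\sigma^*$.

Let $\cA$ be the algebra of $M$-invariant differential operators on $\cV$ with polynomial coefficients. It acts by scalars on the irreducible components. For all $(A,\omega)$, the representation $\pi_{A,\omega}\otimes d\ro^*$ maps $\cE$ into $\cA$. Differentiating \eqref{psiQ} at $e$, we see that $\eta(\psi)$ is the tuple of eigenvalues of the generators of $\cE$ on $u$.

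\subsection{Eigenvalues as polynomials}

Decompose $W=W_1\oplus\dots\oplus W_q$ into irreducibles, and accordingly $A=(A_1,\dots,A_q)$. The Euler operators of the $W_j$ belong to $\cA$, so joint eigenvectors of $\cA$ are multihomogeneous. The next lemma extends the known polynomial dependence of eigenvalues on highest weights for multiplicity free actions, cf.~\cite{Kn}.

\begin{lemma}\label{polynomial}
There are nonconstant multihomogeneous $h_1,\dots,h_r\in\fS(W)$, independent of $\ro$, and finitely many $v\in\cV$, of degree $O(R)$, such that:
\begin{enumerate}
\item[\rm(i)] the vectors $vh^\al$, $\al\in\bN^r$, are joint eigenvectors of $\cA$, and every joint eigenvalue occurs on one of them;
\item[\rm(ii)] the tuple $\eta_v(A,\omega,\al)$ of eigenvalues of the generators of $\cE$ on $vh^\al$ is a polynomial of degree $O(1)$ with $R$-moderate coefficients;
\item[\rm(iii)] each monomial of $\eta_v$ is a product of coordinates of $A$ and $\omega$ and of factors $\al_ia'a''$, where $a',a''$ are coordinates of one $A_j$ and $h_i$ has positive degree in $W_j$.
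\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a maximal unipotent subgroup of the complexification of $M^\circ$. Let $h_1,\dots,h_r$ be multihomogeneous weight vectors generating $\fS(W)^U$, with weights $\mu_1,\dots,\mu_r$.

The sum of all irreducible $H_0$-modules is a finitely generated algebra under the Cartan product. The $U$-invariants of its tensor product with $\fS(W)$ are also finitely generated \cite[Th.~9.4]{Gr}. Take generators which are homogeneous for the degree and for the dominant $H_0$-weight. A monomial in them lying in $\cV^U$ has only $O(R)$ factors of nonzero $H_0$-weight. So $\cV^U$ is generated over $\fS(W)^U$ by elements of degree $O(R)$.

Each space $\fS(W)_{\mu_i}$ is one-dimensional. Indeed, two independent elements $h,h'$ of it and a weight vector $v\in\cV^U$ would give $n+1$ independent vectors $vh^jh'^{\,n-j}$ of equal weight, contradicting \eqref{frobenius}.

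Let $T^+$ be the normaliser in $M$ of the maximal torus and of the positive system. It acts on weights through a finite group. By Clifford theory, $\cV_\mu$ is multiplicity free under the stabiliser of $\mu$ in $T^+$. Let $T^+(\mu)$ be the common stabiliser of $\mu,\mu_1,\dots,\mu_r$. Each $h_i$ is an eigenvector of $T^+(\mu)$. We choose the module generators $v$ so that each lies in a $T^+(\mu)$-irreducible subspace of some $\cV_\mu$.

For $\al$ outside finitely many proper affine subspaces, the stabiliser of $\mu'=\mu+\sum\al_i\mu_i$ is exactly $T^+(\mu)$. Then $vh^\al$ lies in an irreducible component of the multiplicity free module $\cV_{\mu'}$, so it is an eigenvector of every $B\in\cA$. By Leibniz's rule,
\begin{equation}\label{leibniz}
h^{-\al}B(vh^\al)=\sum_{|\gamma|\le{\rm ord}\,B}\al^\gamma v_\gamma\ ,
\end{equation}
with rational functions $v_\gamma$ independent of $\al$. The sum lies in $\bC v$ for a Zariski dense set of $\al$, hence $v_\gamma\in\bC v$ for all $\gamma$. So all the $vh^\al$ are eigenvectors, with eigenvalues polynomial in $\al$. They span $\cV^U$, and (i) follows.

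Now expand the image of a generator of $\cE$ in monomials in $(A,\omega)$. The coefficient $B$ of a monomial of degree $e_j$ in $A_j$, $1\le j\le q$, belongs to $\cA$. It is a combination of products containing $e_j$ creation or annihilation operators of $W_j$. Since $B$ commutes with the Euler operators, we may keep only the products in which, for every $j$, exactly half of these are derivations. In \eqref{leibniz}, a derivation in $W_j$ contributes at most one factor $\al_i$, and only if $h_i$ depends on $W_j$. This proves (iii).

It also shows that $B$ is the image of a fixed $M$-invariant element of $\fU\big(\mathfrak u(W)\oplus\fh\big)$ with algebraic coefficients. By Lemma \ref{eigenvalues}, applied to the representations $\fS^n(W)\otimes V_\ro^*$ of ${\rm U}(W)\times H$, its eigenvalues for $|\al|=O(1)$ are moderate. Interpolation in $\al$ gives (ii).
\end{proof}

The eigenvalue of $-\sum X_i^2$ on a unit eigenvector $u$ of multidegree $(n_1,\dots,n_q)$ is
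\begin{equation}\label{energy}
E=\sum_i\|\pi_{A,\omega}(X_i)u\|^2=|\omega|^2+\sum_j\|A_j\|_{\rm HS}^2\Big(1+\frac{2n_j}{\dim W_j}\Big)\ .
\end{equation}
Here we used the orthogonality of different multidegrees, and Schur's lemma for the form $\sum_i|\langle\cdot,A_jX_i\rangle|^2$ on $W_j$.

\subsection{Proof of Proposition \ref{Q}}

{\it The polynomials.} Expand the exponential in \eqref{psiQ}. The term of order $l$ comes from
$$
\frac1{l!}\int_H(kX)^l\otimes\ro^*(kk_0\inv k\inv)\,dk\in\big(\fU(\fn^+)\otimes\End V_\ro^*\big)^H\ .
$$
By Burnside's theorem and averaging, this is the image of an element of $\cE$ of degree $l$. The generators of degree $0$ act on $V_\ro^*$ as fixed scalars. So, for all $(A,\omega,\al)$, the eigenvalue of this term on $vh^\al$ is $F_l\big(\eta_v(A,\omega,\al);x\big)$, where $F_l(\cdot\,;x)$ is a polynomial of degree at most $l$. We can choose it continuous in $x$ and independent of $M,W,v$.

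The usual bounds for $a$ and $a^*$, with \eqref{energy}, give
$$
\|\pi_{A,\omega}(X)^lu\|\le\big(C|X|\sqrt{El}\,\big)^l\ .
$$
If $|x|\le R$, then $|X|\le CR^2$. Let $C_0$ be a constant, to be fixed below. There is an integer $n_0=O(R^5)$, $n_0\ge1$, such that $|F_l|\le2^{-l}$ whenever $l\ge n_0$ and $E\le C_0R$. Set
$$
P_0=d_\ro\sum_{l\le n_0}F_l\ ,\qquad P_n=d_\ro F_{n_0+n}\quad(n\ge1)\ .
$$
The series in (i) converges to $\psi$. By unitarity, $|\sum_lF_l|\le1$ for all $(A,\omega,\al)$. Hence
\begin{equation}\label{grid}
\big|P_n\big(\eta_v(A,\omega,\al);x\big)\big|\le2^{1-n}d_\ro\qquad\text{if }\al\in\bN^r\text{ and }E\le C_0R\ .
\end{equation}

{\it The cubes.} Let $D\ge1$ bound the degree of $\eta_v$, and set $\eps=1/\big(2D(n_0+n)\big)$. Take a trace function with $|\eta(\psi)|\le R$, and let $(v,A^0,\omega^0,\al^0)$ be its parameters. Then $E\le R$ and all $A^0_j\ne0$. Let $|A_j|$ be the maximum norm in our coordinates. Renumber the blocks so that
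$$
\eps\ge|A^0_1|\ge\dots\ge|A^0_{q'}|\ ,\qquad|A^0_j|>\eps\quad(j>q')\ .
$$
Let $I$ be the set of $i$ such that $h_i$ depends only on $W_1,\dots,W_{q'}$. For $i\in I$, let $j(i)$ be the first index of a block on which $h_i$ depends.

We freeze part of the parameters. For $i\notin I$, set $\al_i=\al^0_i$. By \eqref{energy}, $\al_i\le CR\eps^{-2}$. For $j>q'$, let $r_j$ be the power of $2$ with $|A^0_j|\le r_j<2|A^0_j|$.

The remaining variables are $\omega$, $\theta_j$, $s_j$, $t_i$, in the box
$$
|\omega|\le c\sqrt R\ ,\quad|\theta_j|\le1\ (j\le q)\ ,\quad0\le s_j\le1\ (j\le q')\ ,\quad0\le t_i\le cR\ (i\in I)\ ,
$$
again with maximum norms. We substitute
$$
r_j=\eps s_1\cdots s_j\ \ (j\le q')\ ,\qquad A_j=r_j\theta_j\ ,\qquad\al_i=t_i/r_{j(i)}^2\ \ (i\in I)\ .
$$
For a suitable integer constant $c$, the box contains a point giving $(A^0,\omega^0,\al^0)$. By Lemma \ref{polynomial}(iii), the denominators cancel, because $r_j/r_{j(i)}$ is a monomial in $s$ for $j(i)\le j\le q'$. So $\eta_v$ becomes a polynomial on the box, of degree $O(1)$ and with $(R+n)$-moderate coefficients. As $\psi$ varies, only finitely many such boxes and polynomials arise. Together they define $p_n$ and $Y_n$, and (i) holds.

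{\it The estimate.} Consider a point of a box where all $s_j>0$ and all $\al_i$ are integers. We check that $E=O(R)$ there. For $j>q'$, the degree $n_j$ is frozen and $|A_j|\le2|A^0_j|$. For $j\le q'$,
$$
r_j^2n_j\le\deg v+C\sum_{i\notin I}\eps^2\al_i+C\sum_{i\in I}t_i=O(R)\ .
$$
The constants do not depend on $n_0$ or $n$. This fixes $C_0$, and \eqref{grid} holds at all these points.

In each variable $t_i$, the function $P_n(p_n(\cdot);x)$ is a polynomial of degree at most $1/(2\eps)$, and the points just considered form a grid of step at most $\eps^2$. By Markov's inequality, a polynomial $F$ of this degree on $[0,cR]$ satisfies $\eps^2\|F'\|_0\le\frac12\|F\|_0$. So $\|F\|_0$ is at most twice its maximum on the grid.

Applying this in each $t_i$, and using continuity in $s$, we get $|P_n(p_n(\cdot);x)|\le2^{r+1-n}d_\ro$ on the whole box. Since the total degree and $d_\ro$ are $(R+n)^{O(1)}$, Markov's inequality now gives (ii).\qed

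\section{Trace functions on the simple factors}\label{simple}

Let $(S,K_S)$ be one of the pairs $(S_j,K_j)$. Then $K_S=K_c$ or $K_S=K_c\times\bR$, with $K_c$ compact and connected. We treat the second case. In the first, one omits the parameter $\chi$ and Lemma \ref{continuity}.

Let $\theta$ be the coordinate on $\bR$, normalised so that it maps the centre $Z(S)$ onto $2\pi\bZ$. For $\ro\in\widehat{K_c}$, set $\ro_\chi=\ro\otimes e^{i\chi\theta}$. If $\chi\in\bQ$, this is a type for a quotient of $S$ with finite centre.

We choose an Iwasawa decomposition $S=N_0AK_S$, and the Cartan subalgebras used below, over the algebraic numbers. Fix symmetric generators $b_i$ of $\fU(\fs)^{K_S}$ with algebraic coefficients, including $-i\partial_\theta$ and separating elements for $K_c$. Let $\eta(\psi)$ be the tuple of their eigenvalues. Let $\Xi$ be Harish-Chandra's function, lifted from the adjoint group.

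\begin{proposition}\label{S}
Let $|\ro|\le R$, and assume that $\ro_\chi$ is commutative for some $\chi$. There are an $R$-moderate map $p$ on a union of cubes $Y$, and a smooth function $\psi_y(x)$ on $Y\times S$, such that:
\begin{enumerate}
\item[\rm(i)] every tempered trace function $\psi$ of a type $\ro_\chi$, with $|\eta(\psi)|\le R$, equals $\psi_y$ for some $y$ with $p(y)=\eta(\psi)$;
\item[\rm(ii)] $y\mapsto\psi_y(x)$ is formally composite for every $x$;
\item[\rm(iii)] for $|x|\le R$ and every $k$, its $C^k$-norm is at most $R^{O(1)}\Xi(x)$.
\end{enumerate}
\end{proposition}

\subsection{Principal series}

Let $M_0$ be the centraliser of $A$ in $K_S$. By hypothesis, the invariant differential operators on one of the bundles defined by $\ro_\chi$ commute. Their principal symbols, evaluated at a regular element of $\fa$, fill the commutant of $M_0$. So $\ro$ is multiplicity free under the projection of $M_0$ to $K_c$. This argument is Deitmar's \cite{De}.

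Let $\sigma$ be one of the irreducible components, with projection $P_\sigma$. The minimal principal series with parameters $\sigma\otimes e^{i\chi\theta}$ and $\nu\in\fa_\bC^*$ contains $\ro_\chi$ once, and these are the only minimal principal series containing $\ro_\chi$. Writing $x=n\,a(x)\kappa(x)$, the corresponding trace is
$$
\psi_{\sigma,\chi,\nu}(x)=\frac{d_\ro}{d_\sigma}\int_{K_S/Z(S)}a(kxk\inv)^{\nu+\rho}\,\tr\big(P_\sigma\,\ro_\chi(\kappa(kxk\inv))\big)\,dk\ ,
$$
where $\rho$ is half the sum of the positive restricted roots. It is jointly analytic, and entire in $(\chi,\nu)$.

The differentials of $\log a(x)$ and $\theta(\kappa(x))$ are invariant under left translation by the cocompact group $N_0AZ(S)$. So both functions are Lipschitz. This gives
\begin{equation}\label{entire}
|\psi_{\sigma,\chi,\nu}(x)|\le d_\ro\,e^{C(1+|x|)(1+|\chi|+|\nu|)}\qquad(\chi\in\bC,\ \nu\in\fa^*_\bC)\ .
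\end{equation}
It also shows that a ball of radius $R$ meets each coset of $Z(S)$ in $O(R)$ points. The standard estimates for $\Xi$ \cite[Ch.~4]{Wa} then give
\begin{equation}\label{Xi}
\Xi(x)\ge e^{-C(1+|x|)}\ ,\qquad\int_{|x|\le R}\Xi(x)^2\,dx\le R^{O(1)}\ .
\end{equation}

Let $\eta(\sigma,\chi,\nu)$ be the tuple of scalars by which the $b_i$ act on the type $\ro_\chi$ of this principal series. Modulo $\fn_0\fU(\fs)$, each $b_i$ belongs to $\fU(\fa)\fU(\fk_S)^{M_0}$. By Lemma \ref{eigenvalues}, $\eta(\sigma,\chi,\nu)$ is therefore a polynomial in $(\chi,\nu)$ of degree $O(1)$ with moderate coefficients.

\subsection{The tempered spectrum}

Let $\cH_\chi$ be the space of functions $F:S\to\End V_\ro$ which satisfy $F(xk)=F(x)\ro_\chi(k)$ and are square integrable modulo $K_S$. By restriction, we identify all these spaces with $L^2(N_0A,\End V_\ro)$. Then $b_i$ becomes a left-invariant differential operator $b_i^\chi$ on $N_0A$, depending polynomially on $\chi$.

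For rational $\chi$ these operators commute, because by the subrepresentation theorem $\ro_\chi$ occurs at most once in each irreducible representation. Hence they commute for all $\chi$. The algebra they generate contains an elliptic operator, so they have a joint spectral resolution. Its support $\Sigma_\chi$ satisfies
\begin{equation}\label{distance}
\dist(\eta,\Sigma_\chi)^2=\inf_{\|F\|=1}\sum_i\|(b_i^\chi-\eta_i)F\|^2\ ,
\end{equation}
where $F$ ranges over the intersection of the Sobolev spaces.

\begin{lemma}\label{continuity}
For $\chi,\chi',\eta$ in bounded sets, with $\eta\in\Sigma_\chi$, we have $\dist(\eta,\Sigma_{\chi'})\le C_\ro|\chi-\chi'|$. Moreover, $\eta(\psi)\in\Sigma_\chi$ for every tempered trace function $\psi$ of type $\ro_\chi$.
\end{lemma}

\begin{proof}
Take a unit vector $F$ in the spectral subspace of a small ball around $\eta$. By ellipticity its Sobolev norms are bounded, so $\|(b_i^\chi-b_i^{\chi'})F\|\le C_\ro|\chi-\chi'|$. The first statement follows from \eqref{distance}.

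If $\psi$ is tempered and $\eta=\eta(\psi)$, weak containment gives $L^2$-unit vectors $u_n\in C_c^\infty(S)$ with $\sum_i\|(b_i-\eta_i)u_n\|^2\to0$. Decompose $L^2(S)$ under right translations by $K_S$. For each $n$ we find a unit vector with the same bound in the space associated with a single type. By our choice of generators, this type is eventually $\ro_{\chi_n}$, with $\chi_n\to\chi$. So $\dist(\eta,\Sigma_{\chi_n})\to0$, and $\eta\in\Sigma_\chi$ by the first part.
\end{proof}

\begin{lemma}\label{sheets}
The interval $[-R,R]$ is a finite union of nondegenerate closed intervals with moderate endpoints, on each of which $\Sigma_\chi$ is the union of a fixed finite family of sets
\begin{equation}\label{Ej}
E_j(\chi)=\big\{\eta(\sigma_j,\chi,\nu_j+\chi\nu'_j+i\nu):\nu\in\fa_j^*\big\}\ .
\end{equation}
Here $\fa_j\subseteq\fa$ is the split component of a standard parabolic subgroup, and $\nu_j,\nu'_j$ are moderate and orthogonal to $\fa_j^*$.
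\end{lemma}

\begin{proof}
First let $\chi$ be rational. We use three theorems on groups with finite centre, all of which can be found in \cite{Wa}.

By Harish-Chandra's Plancherel theorem, $\Sigma_\chi$ is the closure of the set of eigenvalues on the type $\ro_\chi$ in the representations $\Ind_P(\del\otimes e^{i\nu})$. Here $P=M_PA_PN_P$ is standard, $\del$ is in the discrete series of $M_P$, and $\nu\in\fa_P^*$. Whether $\ro_\chi$ occurs does not depend on $\nu$.

By Casselman's theorem, $\del$ embeds in a minimal principal series of $M_P$, with parameter $\nu_0\in(\fa\cap\fm_P)^*_\bC$. By induction in stages, the eigenvalues in question are $\eta(\sigma,\chi,\nu_0+i\nu)$ for some $\sigma$. Comparing infinitesimal characters, $\nu_0$ is the image of a Harish-Chandra parameter $\la$ of $\del$ under one of finitely many fixed linear maps with algebraic coefficients.

Finally, some irreducible constituent of $\del_{|M_P^\circ}$ has a type in common with $\ro_\chi$. Let $\mu$ be its highest weight, and $\la$ the parameter of the constituent. By the description of the types in the discrete series,
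$$
\mu=\la+\rho_n-\rho_c+\gamma\ ,
$$
where $\gamma$ is a sum of roots positive on $\la$, and $\rho_n,\rho_c$ are the half sums of the noncompact and compact positive roots. Taking the inner product with $\la$ gives $|\la|\le|\mu|+C=O(R)$. Now $\mu-i\chi\,d\theta$ is the restriction of a weight of $\ro$, and $2(\mu-\la)$ lies in the root lattice. So $\la-i\chi\,d\theta$ lies in a finite set of moderate vectors, independent of $\chi\in[-R,R]$.

We thus have one finite list of sets \eqref{Ej}. The eigenvalue of the Casimir operator on $E_j(\chi)$ is
\begin{equation}\label{casimir}
-|\nu|^2+O\big(R^{O(1)}\big)\ ,
\end{equation}
so their parametrisations are proper, uniformly in $\chi$. Write $E_I(\chi)=\bigcup_{j\in I}E_j(\chi)$ and
$$
\Omega_I=\big\{\chi\in[-R,R]:\Sigma_\chi=E_I(\chi)\big\}\ .
$$
We have shown that the $\Omega_I$ cover the rational points. They are closed, by properness and Lemma \ref{continuity}. Hence they cover $[-R,R]$.

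The conditions $E_I(\chi)=E_{I'}(\chi)$ are first-order formulas in $O(1)$ variables, built from polynomials of degree $O(1)$ with moderate coefficients. Take a cylindrical algebraic decomposition adapted to all these polynomials \cite[Ch.~11]{BPR}. Its division points on the $\chi$-axis are roots of polynomials obtained in $O(1)$ rounds of taking coefficients and subresultants of pairs. So they are moderate, however many polynomials there are.

On an open interval $J\subset[-R,R]$ free of division points, each of these conditions holds everywhere or nowhere. Therefore any two of the relatively closed sets $\Omega_I\cap J$ are equal or disjoint. By connectedness, $\overline J\subseteq\Omega_I$ for some $I$.
\end{proof}

\subsection{Proof of Proposition \ref{S}}

For each interval of Lemma \ref{sheets}, and each $E_j$ in its family, take the box of points $y=(\chi,\nu)$ with $\chi$ in the interval and the coordinates of $\nu$ bounded by $R^C$. Set
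$$
\psi_y=\psi_{\sigma_j,\chi,\nu_j+\chi\nu'_j+i\nu}\ ,\qquad p(y)=\eta(\sigma_j,\chi,\nu_j+\chi\nu'_j+i\nu)\ .
$$
Then $p$ is $R$-moderate. By \eqref{casimir}, for a large integer $C$ its image contains all points of the sets $\Sigma_\chi$ with $|\eta|\le R$.

For $u\in\fU(\fs)$, the number $u\psi_y(e)$ does not change if $u$ is averaged over $K_S$. So it is a polynomial in $p(y)$, the same on all cubes, and the same polynomial computes $u\psi(e)$ from $\eta(\psi)$. By analyticity in $x$, this gives (i).

Apply to $\psi_y(x)$ a functional in $y$ as in \eqref{dual}. The result is an analytic function of $x$ whose derivatives all vanish at $e$. So it is zero, and (ii) holds.

For rational $\chi$, $\psi_y$ is a trace function of a tempered representation of a group with finite centre. The estimate of Cowling, Haagerup and Howe \cite{CHH} for its coefficients gives
$$
|\psi_y(x)|\le d_\ro^2\,\Xi(x)\ .
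$$
By continuity this holds on all of $Y$.

Let $|x|\le R$. On each cube, $y\mapsto\psi_y(x)/\big(d_\ro^2\Xi(x)\big)$ is bounded by $1$. By \eqref{entire} and \eqref{Xi}, it extends to an entire function bounded by $e^n$ on the polydisc of radius $4$, for an integer $n=R^{O(1)}$. Cut its Taylor series at degree $2n$. The remainder is bounded by $1$ on the polydisc of radius $2$, so its derivatives are bounded on the cube. Markov's inequality, applied to the Taylor polynomial, gives (iii).\qed

\section{Extending spherical transforms}\label{conclusion}

\begin{proof}[Proof of Proposition \ref{estimate}]
To each $\xi\in\Sigma_\cD$ we attach the type $\tau$ and the restriction of $\ro^\sharp$ to the product of $H$ and the compact factors of the $K_j$. We call these the discrete data of $\xi$. By Proposition \ref{splitting}(ii), the separating elements define a polynomial map $q_0$ which takes integer values on $\Sigma_\cD$ and determines the discrete data. For $|\xi|\le R$, it takes $R^{O(1)}$ values, and the Casimir operators show that the highest weights involved are $R^{O(1)}$.

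Using cut-offs in $q_0(\xi)$, we may therefore restrict ourselves to the set $\Sigma'$ of points with $|\xi|\le R$ and fixed discrete data. We may also replace $f$ by its component of type $\tau$.

Then $\int_Gf(x)\pi(x\inv)\,dx=\cG f(\xi)P_\tau$. Taking the trace on the $\ro^\sharp$-isotypic space, we obtain
\begin{equation}\label{trace}
\cG f(\xi)=\frac1{d_\tau}\int_\cF f(x)\Psi(x\inv)\,dx\ .
\end{equation}
Here $\Psi$ is as in Proposition \ref{splitting}(iii), and $\cF\subset\tilde G$ is a Borel lift of $\{|x|\le R\}$ contained in a ball of radius $O(R)$.

Let $\eta$ be the tuple formed by $\zeta$ and $\eta(\psi_0),\dots,\eta(\psi_\ell)$. By Proposition \ref{splitting}(ii), $\eta=q(\xi)$ for a fixed polynomial map $q$. So $|\eta|\le R^{O(1)}$ on $\Sigma'$.

Apply Proposition \ref{Q} to $Q$ and Proposition \ref{S} to each $S_j$, with a power of $R$ in place of $R$. For each $n$, take the product of the resulting maps with the identity map of a box in $\zeta$. This is an $(R+n)$-moderate map $\tilde p_n$ whose image contains $q(\Sigma')$. Writing $x\inv=(z,x_0,\dots,x_\ell)$, define
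$$
g_n(\zeta,y_0,\dots,y_\ell)=\frac1{d_\tau}\int_\cF f(x)\,e^{i\zeta\cdot z}\,P_n\big(p_n(y_0);x_0\big)\prod_{j=1}^\ell\psi_{y_j}(x_j)\,dx\ .
$$
The integrand is formally composite for each $x$, hence so is $g_n$. The group $N\rtimes(Z_0\times H_0)$ has polynomial growth. So the two propositions, the Cauchy--Schwarz inequality and \eqref{Xi} give, for every $k$,
$$
\|g_n\|_k\le2^{-n}(R+n)^{O(1)}\|f\|_{L^2}\ .
$$

By Theorem \ref{cubes}, for every $m$ we can write $g_n=h_{n,m}\circ\tilde p_n$, with $h_{n,m}$ smooth and
$$
\|h_{n,m}\|_m\le2^{-n}(R+n)^{O(1)}\|f\|_{L^2}\ .
$$
The restriction of $h_{n,m}\circ q$ to $\Sigma'$ does not depend on $m$. By \eqref{trace}, the sum over $n$ of these restrictions is $\cG f$.

Consider the Fr\'echet space of restrictions to $\Sigma'$ of smooth functions with bounded derivatives. After multiplication by a cut-off to $|\xi|\le R+1$, the last estimate shows that the series converges absolutely in every quotient seminorm of this space. So $\cG f$ belongs to it, with $m$-th seminorm at most $R^{O(1)}\|f\|_{L^2}$. This proves Proposition \ref{estimate}, and with it Theorems \ref{types} and \ref{main}.
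\end{proof}

\section{Appendix: a Chevalley lemma for families of curves}

We prove Lemma \ref{chevalley}. The use of ultraproducts to obtain uniform bounds of this kind follows \cite{BDLD}.

We need the nested approximation theorem (\cite{Po}, see \cite[Th.~5.8]{Ro}). Consider a polynomial system over a field, with a solution in formal power series in two groups of variables, in which certain unknowns involve only the first group. Then there is a solution in algebraic power series with the same restriction, agreeing with the given one to any prescribed order.

Suppose that for each $l\ge m$ there is a counterexample $(\Gamma_l,P_l)$. Then $\Gamma_l\ne\emptyset$, and $P_l(0)=0$ for $l\ge1$. Let $\bK$ be the ultrapower of $\bC$ along a nonprincipal ultrafilter. It is an algebraically closed field. The ultraproduct $\Gamma$ of the $\Gamma_l$ is a set of curves of degree at most $D$ over $\bK$. The coefficients of the $P_l$ define $P\in\bK[[\xi]]$, and $P\circ\gamma=0$ for all $\gamma\in\Gamma$.

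Each coefficient of $P\circ\gamma$ is a polynomial in $\gamma\in\bK^{dD}$, so it vanishes on the Zariski closure of $\Gamma$. Let $Z_1,\dots,Z_k$ be the irreducible components of this closure. Choose $\gamma_i\in Z_i$ and generators $f_{ij}$ of the ideal of $Z_i$. Let $z$ be a variable in $\bK^{dD}$. The linear system
$$
P^*(\xi)=\sum_{a=1}^d\big(\xi_a-(\gamma_i+z)_a(t)\big)u_{ia}(\xi,z,t)+\sum_jf_{ij}(\gamma_i+z)\,w_{ij}(\xi,z,t)\ ,
$$
$1\le i\le k$, has a formal solution with $P^*=P$. By nested approximation, it has an algebraic solution in which $P^*$ depends only on $\xi$ and has the same $m$-jet as $P$.

Substitute $\xi=(\gamma_i+z)(t)$. Each coefficient of $P^*\circ\gamma$ is a polynomial in $\gamma$ which vanishes in the completed local ring of $Z_i$ at $\gamma_i$, hence on $Z_i$. Therefore
\begin{equation}\label{vanish}
P^*\circ\gamma=0\qquad\text{for all }\gamma\in\Gamma\ .
\end{equation}

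An algebraic power series is a regular function on an \'etale neighbourhood of the origin. So $P^*$ is the first component of the solution $w(\xi)$, with $w(0)=0$, of a square polynomial system $F(\xi,w)=0$ over $\bK$ with $\partial_wF(0,0)$ invertible. Represent $F$ by complex systems $F_l$ of the same degree. For almost all $l$, the implicit function theorem gives a convergent solution of $F_l=0$. The Taylor coefficients of its first component $P_l^*$ represent those of $P^*$. In particular, $P^*_l$ and $P_l$ have the same $m$-jet for almost all $l$.

Since $(\Gamma_l,P_l)$ is a counterexample, there is then $\gamma^{(l)}\in\Gamma_l$ with $P^*_l\circ\gamma^{(l)}\ne0$. The order of vanishing of this series is the multiplicity of the origin as an isolated solution of
$$
F_l\big(\gamma^{(l)}(t),w\big)=0\ ,\qquad w_1=0\ .
$$
By B\'ezout's inequality, it is bounded independently of $l$. So the curve $\gamma\in\Gamma$ represented by the $\gamma^{(l)}$ satisfies $P^*\circ\gamma\ne0$. This contradicts \eqref{vanish}.\qed

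\end{document}
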